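\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round,authoryear]{natbib}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dGH}{d_{\mathrm{GH}}}
\newcommand{\dGHbij}{d_{\mathrm{GH}}^{\,\mathrm{bij}}}
\newcommand{\Dist}{\mathit{Dist}}
\DeclareMathOperator{\dis}{dis}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rot}{rot}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Approximating the Gromov--Hausdorff distance:\\
a scheme in the plane, a constant in space,\\ and hardness beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}

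\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time approximation scheme for the Gromov--Hausdorff distance $\dGH$ between
finite subsets of the Euclidean plane. The best previous ratio was about $356$ \citep{Majhi2026}.
We also determine the approximation class of $\dGH$ in every fixed dimension $d\ge2$. In the plane
the problem is NP-hard, and it has no fully polynomial scheme unless $\mathrm P=\mathrm{NP}$. In
$\R^3$ it has a polynomial-time constant-factor approximation, but the factor $1.01$ is NP-hard.
From $\R^4$ on, every constant factor is NP-hard, and so is a fixed power of the number of points.
The planar scheme rests on a packing lemma: at each scale, the places where an optimal
correspondence still needs a finer description form a one-dimensional set. The change between
dimensions three and four comes from local rotations, which are coupled along an outerplanar graph
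in $\R^3$ and can be coupled along any graph in $\R^4$.
\end{abstract}

\smallskip
\noindent\textbf{ACM CCS:} Theory of computation $\rightarrow$ Computational geometry;
Approximation algorithms analysis.

\section{Introduction}
\label{sec:intro}

How accurately can the Gromov--Hausdorff distance between finite sets $X,Y\subset\R^d$ be computed
in polynomial time? We show that, unless $\mathrm P=\mathrm{NP}$, the answer changes twice with the
dimension. Every ratio above $1$ is attainable in the plane. In $\R^3$ some constant ratios are
attainable and others are not. In $\R^4$ none is.

A \emph{correspondence} is a set $R\subseteq X\times Y$ in which every point of $X$ and of $Y$
occurs. For pairs $p=(x,y)$ and $q=(x',y')$ put $\dis(p,q):=\bigl||x-x'|-|y-y'|\bigr|$. Then
\citep{BBI2001}
\[
\dGH(X,Y)=\tfrac12\min_R\Dist(R),\qquad\text{where}\quad \Dist(R):=\sup_{p,q\in R}\dis(p,q).
\]
We use $\Dist$ for arbitrary sets of pairs. If $|X|=|Y|$, minimizing over bijections only defines the
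bijective distance $\dGHbij$.

\paragraph{Prior work.}
Small constant ratios are NP-hard for general finite metrics and even for trees
\citep{Schmiedl2017,AFNSW2018,BGP2026}. On the line, \citet{MVW2024} obtained the ratio $\frac54$.
\citet{Majhi2026} obtained the first constant ratio in the plane, $(1+\varepsilon)K_0$ with
$K_0<356$, by fixing a frame and choosing local reflections with 2-SAT. He showed that his algorithm
can lose a factor of $55$, asked for the best attainable ratio, and left $d\ge3$ untreated.

\paragraph{Our contribution.}
We answer the planar question and classify the higher dimensions. Both algorithms start from Majhi's
frame, which fixes one coordinate of every point up to $O(\dGH)$. There are three further ingredients.
\begin{enumerate}[leftmargin=*]
\item \emph{Packing.} In the plane, each optimal pair is enclosed in nested boxes, one per scale.
Refinement can stop once all choices from nearby boxes are compatible. The places where it cannot
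stop have linear covering numbers (Lemma~\ref{lem:packing}). A random cut therefore meets only
logarithmically many boxes, and a dynamic program can guess them.
\item \emph{Rotations.} In $\R^3$, either a point has boundedly many possible images, or its
neighborhood moves rigidly about a computable axis. The constraints among these motions have an
outerplanar spanner (Lemma~\ref{lem:spanner}). Their effect on the discrete choices can be expressed
by cosets in a fixed finite group (Theorem~\ref{thm:space}).
\item \emph{Winding.} In $\R^4$, chains of rotating polygons of two sizes can cross without
interacting. Winding numbers then encode integer linear systems (Theorem~\ref{thm:hard4}).
\end{enumerate}
Dynamic programming over cuts follows \citet{Arora1998} and \citet{Mitchell1999}. Multiscale guessing
was used for distortion problems by \citet{NR2015}, and separators for sets of low fractal dimension
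by \citet{SS2017}. Other borrowed tools are credited where they appear.

\paragraph{Main result.}
Inputs have rational coordinates. Write $n=|X|+|Y|$, let $D$ be the larger diameter, and let
$\delta_{\min}$ be the least positive value of $\dis$ on pairs from $X\times Y$. We count arithmetic
operations, including square roots. The quantity $\log(2+D/\delta_{\min})$ is polynomial in the
input length.

\begin{theorem}[Approximability by dimension]
\label{thm:main}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item For $d\le2$ and $\varepsilon\in(0,\frac12]$, a deterministic algorithm finds a correspondence $R$ with
\[
\tfrac12\Dist(R)\le(1+\varepsilon)\,\dGH(X,Y)
\]
in $\bigl(n\log(2+D/\delta_{\min})\bigr)^{\varepsilon^{-O(1)}}$ operations. For $d=2$ the ratio
$1+n^{-C}$ is NP-hard for some constant $C$.
\item For $d=3$, a deterministic polynomial-time algorithm finds a correspondence $R$ with
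$\frac12\Dist(R)\le K\,\dGH(X,Y)$, for an absolute constant $K$. The ratio $1.01$ is NP-hard.
\item For $d\ge4$ the ratio $n^{c}$ is NP-hard, for an absolute constant $c>0$.
\end{enumerate}
\end{theorem}

The factor $n^c$ uses the recent polynomial hardness of syndrome decoding \citep{OpenAI2026}.
Hardness of every constant ratio in (c) needs only the classical theorem of \citet{ABSS1997}.

\paragraph{The bijective distance.}
Part (c) also holds for $\dGHbij$. Our algorithms produce correspondences, and we make no claim
about $\dGHbij$ in dimensions two and three.

\paragraph{Organization.}
Section~\ref{sec:hard} proves the lower bounds. Section~\ref{sec:frame} contains the setup shared by
the algorithms. Section~\ref{sec:plane} gives the planar scheme. Sections~\ref{sec:blocks}
and~\ref{sec:space} treat $\R^3$, and Section~\ref{sec:open} records what remains open.

\section{Obstructions to approximation}
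\label{sec:hard}

Each reduction places small clusters at integer points. All gaps are at least inverse polynomial, so
irrational coordinates can be rounded at the end. We first stop the clusters from being permuted.

\begin{lemma}[Clusters]
\label{lem:clusters}
Let $k\in\{2,3\}$ and let $B$ be a positive integer. Form $\mathcal P$ from at least two integer points
of $[-B,B]^k$ by adding the \emph{markers} $10^jBe_j$, $1\le j\le k$, and $10^{k+1}Be_1$. Put
$\delta=1/(20\diam\mathcal P)$. Suppose each of $X,Y\subset\R^d\supseteq\R^k$ consists of one nonempty
cluster within $\delta$ of each point of $\mathcal P$. Then a correspondence of distortion at most
$\delta$ only pairs clusters belonging to the same point.
\end{lemma}

\begin{proof}
The induced self-correspondence of $\mathcal P$ has distortion at most $5\delta$. Distances in
$\mathcal P$ are square roots of integers, so distinct ones differ by at least $10\delta$. The induced
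correspondence is therefore a distance-preserving permutation. Each marker is identified by the
distance to its nearest neighbor, so it is fixed. The markers affinely span $\R^k$, so every point is
fixed.
\end{proof}

\paragraph{Dimensions two and three.}
In a \emph{pointing problem}, each node $P$ of a finite point set chooses a vector from a list $L(P)$.
Distinct nodes $P,P'$ \emph{clash} if they choose opposite vectors parallel to $P-P'$.

\begin{lemma}[Pointing]
\label{lem:pointing}
It is NP-hard to decide whether a clash-free choice exists, even for nodes in
$\Z^2\times\{-1,0,1,2\}$ with polynomially bounded coordinates and lists drawn from $(\pm1,0,\pm1)$
and $(0,\pm1,\pm1)$.
\end{lemma}

\begin{proof}
Satisfiability is NP-hard when each clause is entirely negative or entirely positive
\citep{Gold1978}. Take variables $x_1,\dots,x_m$ with $m\ge2$, and clauses $1,\dots,m'$ with the
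negative ones first. Put
\[
f_j=(0,1,(-1)^j),\qquad C_{ij}=(i,\,2j,\,i\bmod2),\qquad J_{ij}=C_{ij}+f_j=C_{i,j+1}-f_{j+1}.
\]
For $1\le i\le m$, the nodes are $C_{ij}$ with $1\le j\le m'$ and $J_{ij}$ with $0\le j\le m'$. Let
$L(J_{ij})=\{-f_j,f_{j+1}\}$. The list of $C_{ij}$ contains the vectors to those of $C_{i\pm1,j}$ that
are nodes. It also contains $f_j$ if $\neg x_i$ occurs in clause $j$, and $-f_j$ if $x_i$ does.

Consider a clash-free choice. The path $C_{1j},\dots,C_{mj}$ has fewer edges than nodes, so some
$C_{ij}$ chooses $\pm f_j$. This selects a literal of clause $j$. If $C_{ij}$ chooses $f_j$, then
$J_{ij}$ must choose $f_{j+1}$, then $J_{i,j+1}$ must choose $f_{j+2}$, and so on. No $C_{ij'}$ with
$j'>j$ can then choose $-f_{j'}$. The selected literals are thus consistent.

Conversely, take a satisfying assignment. Let $J_{ij}$ choose $-f_j$ if $x_i$ is true and $f_{j+1}$
otherwise. In each clause select one true literal, and let the other nodes of the path point along the
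path toward it. A clash parallel to some $f_j$ would involve two nodes with the same $i$, whose choices
have the same second coordinate. Any other clash would need two neighbors on a path pointing at each
other. Neither is possible.
\end{proof}

\begin{theorem}[Hardness in $\R^2$ and $\R^3$]
\label{thm:hard23}
Approximating $\dGH$ is NP-hard within $1.01$ in $\R^3$, and within $1+n^{-C}$ in $\R^2$ for some
constant $C$.
\end{theorem}

\begin{proof}
Normalize the lists of Lemma~\ref{lem:pointing} to unit vectors. For a polynomially large $M$, let $Y$
consist of the sets $MP+L(P)$ and the markers scaled by $M$. Let $X$ consist of $Y$ and the points $MP$.

By Lemma~\ref{lem:clusters}, a correspondence of distortion below $2$ pairs each $MP$ with some
$MP+u_P$, $u_P\in L(P)$. A clash would give distortion exactly $2$, so this choice is clash-free.
Conversely, given a clash-free choice, add the pairs $(MP,MP+u_P)$ to the identity on $Y$. Two pairs
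have $\dis\le1$ if either belongs to the identity. Otherwise they have
\begin{equation}
\label{eq:point}
\dis\le\bigl|\bigl\langle u_P-u_{P'},\,(P-P')/|P-P'|\bigr\rangle\bigr|+O(1/M).
\end{equation}
If $u_P\ne-u_{P'}$, the inner product is at most $\sqrt3$ in absolute value. In the remaining case we
may assume $u_P=(1,0,1)/\sqrt2$, and $P-P'=(a,b,c)$ is not parallel to it. Then
$k:=\sqrt{(a-c)^2+2b^2}\ge1$, and $|a+c|\le k+6\le7k$. The squared cosine between these vectors is
$(a+c)^2/((a+c)^2+k^2)\le49/50$. Since $\sqrt{50/49}>1.01$, the first claim follows.

For the plane, first apply $(a,b,c)\mapsto(b-Na,\,c-N^2a)$ to the nodes and the integer lists. The
images of $u$ and $w$ are parallel exactly when $\langle u\times w,(1,N,N^2)\rangle=0$. Take the integer
$N$ to be more than twice the absolute value of every entry of $u\times w$, for every list vector $u$
and every list vector or node difference $w$. Then no new parallelism arises. Nodes stay distinct, and
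clashes are unchanged. Now normalize and build $X,Y$ as before. Nonparallel integer vectors of
polynomial length span lines at an angle at least inverse polynomial. So for a clash-free choice,
\eqref{eq:point} is at most $2-n^{-O(1)}$.
\end{proof}

\paragraph{Dimension four.}
In \emph{syndrome decoding with gap $\Gamma$} we are given a binary system $Hx=s$ in $m$ unknowns and an
integer $1\le k\le m$. A yes-instance has a solution modulo $2$ of Hamming weight at most $k$. A
no-instance has none of weight at most $\Gamma k$. Distinguishing them is NP-hard for every constant
$\Gamma$ \citep{ABSS1997}, and for $\Gamma=m^{1/200}$ (\citealp[Chapter~7, Corollary~15]{OpenAI2026};
see also \citealp{Gao2026}). We may assume that there are at most $m$ equations and that
$16\le\Gamma\le m$. Put $\gamma=\sqrt\Gamma/4$, and let $q$ be the least multiple of $4$ above $4\gamma$.

\begin{lemma}[Winding]
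\label{lem:winding}
One can construct in polynomial time a graph $G$, with some vertices pinned to values in $\Z/q\Z$,
such that the following holds. In a yes-instance the pins extend to a map into $\Z/q\Z$ that changes
by at most $1$ along each edge. In a no-instance they have no extension into $\R/q\Z$ that changes by
at most $\gamma$ along each edge.
\end{lemma}

\begin{proof}
\emph{Step 1: an integer system.} Construct $A\in\{\pm1\}^{m\times M}$, with $M=m^{O(1)}$, whose
uniformly random column has unbiased, $4$-wise independent entries \citep{ABI1986}. Then
$AA^{\mathsf T}=MI$. A random entry of $A^{\mathsf T}v$ has second moment $|v|^2$ and fourth moment at
most $3|v|^4$. H\"older's inequality gives $\|A^{\mathsf T}v\|_1\ge M|v|/\sqrt3$, as in
\citet{Berger1997}. Comparing support functions, $A[-1,1]^M$ contains the ball of radius $M/\sqrt3$
about $0$. Consider, over the integers,
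\begin{gather*}
Hx-2y=s,\qquad mMx=Az+r,\\
|x_j|\le1,\qquad |y_j|\le m,\qquad |z_j|\le\lceil m\sqrt{3k}\,\rceil,\qquad |r_j|\le M .
\end{gather*}
A yes-instance gives a solution: write $mMx=Az_0$ with $\|z_0\|_\infty\le m\sqrt{3k}$, and round $z_0$.
Conversely, suppose there is a solution with all bounds multiplied by $\gamma$. Then
$mM|x|\le3\gamma mM\sqrt k+\gamma M\sqrt m$. So $x\bmod2$ has weight at most
$|x|^2\le16\gamma^2k=\Gamma k$.

\emph{Step 2: the graph.} Rename the unknowns $\xi_j$ and their bounds $\beta_j$. Start with a vertex
pinned to $0$. Attach to it a cycle $C_j$ of length $q\beta_j$ for each unknown, and a cycle $C_0$
pinned to $0,1,\dots,q-1$. For each nontrivial equation $\sum_ja_j\xi_j=b$, take the closed walk
$C_0^{-b}\prod_jC_j^{a_j}$, of length $\ell$ say. Glue to it the bottom row of a cylindrical grid
$(\Z/\ell\Z)\times\{0,\dots,\ell\}$, and pin the top row to $0$.

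Given a solution, wind $C_j$ around the circle $\xi_j$ times with steps of size at most $1$. The
values on each walk lift to a closed walk in $\Z\cap[-\ell,\ell]$. On row $i$ of its cylinder, use
this lift truncated to $[i-\ell,\ell-i]$. This is the required extension.

Given an extension with steps at most $\gamma<q/4$, the increments around every grid square sum to
zero. Each walk therefore has the same winding number as its top row, namely zero. So the winding
numbers $\xi_j$ of the cycles solve the equations, and $|\xi_j|\le\gamma\beta_j$.
\end{proof}

\begin{theorem}[Hardness in $\R^4$]
\label{thm:hard4}
Syndrome decoding with gap $\Gamma$ reduces in polynomial time to approximating $\dGH$, or $\dGHbij$,
in $\R^4$ within $\Omega(\sqrt\Gamma)$. Consequently Theorem~\ref{thm:main}\textup{(c)} holds for both
distances.
\end{theorem}

\begin{proof}
\emph{Step 1: the layout.} Number the vertices of $G$, and number its edges $1,\dots,b$. Put $W=2q^2$.
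We place \emph{base points} $P\in\Z^2$ with weights $w_P$. Vertex $v$ receives the row of points
$(i,vW^2)$, $0\le i\le bW^3$, of weight $1$. Edge number $e$, joining $u<v$, receives a column of
points of weight $W$, with abscissa $eW^3$ and ordinates
\[
uW^2+W,\qquad (j+\tfrac12)W^2\quad(u\le j<v),\qquad vW^2-qW .
\]
The \emph{class} of $u$ consists of its row and the columns of the edges whose smaller end is $u$. Put
$\lambda(P,P')=|P-P'|/(w_Pw_{P'})$. The coordinates give three facts.
\begin{enumerate}[label=(\roman*)]
\item Each class is connected by steps with $\lambda\le1$.
\item Between the column of an edge $uv$, $u<v$, and row $v$, the least value of $\lambda$ is $q$.
\item All other pairs from different classes have $\lambda\ge W/2=q^2$.
\end{enumerate}
Identify $\R^4$ with $\R^2\times\mathbb C$. Let $\zeta=e^{2\pi\mathrm i/q}$, and let $\sigma$ be a
sufficiently small inverse polynomial. Both $X$ and $Y$ consist of the markers in $\R^2\times\{0\}$ and
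the polygons $\{(P,\sigma w_P\zeta^j):j\in\Z\}$, with the following deletions. For each vertex pinned
to $\alpha$, choose a point $P$ of its row, and delete $(P,-\sigma)$ from $X$ and
$(P,-\sigma\zeta^\alpha)$ from $Y$. Set $\mu_0=\sigma^2|\zeta-1|/q$.

\emph{Step 2: yes-instances.} Let $\theta$ be the extension. Rotate the polygons of class $v$ by
$\zeta^{\theta(v)}$. This is a bijection $X\to Y$, and it preserves distances to markers and within
classes. Take base points $P,P'$ in different classes $u,v$. A squared distance between their polygons
changes by at most $2\sigma^2w_Pw_{P'}|\zeta^{\theta(u)}-\zeta^{\theta(v)}|$, and both distances are at
least $|P-P'|$. So the distance changes by at most
$\sigma^2|\zeta^{\theta(u)}-\zeta^{\theta(v)}|/\lambda(P,P')$. By (ii) and (iii) this is at most $\mu_0$.

\emph{Step 3: no-instances.} Suppose a correspondence has $\Dist(R)\le\gamma\mu_0/4$, which is less than
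$\sigma^2$. By Lemma~\ref{lem:clusters} it preserves base points. Distinct distances within a polygon
differ by $\Omega(\sigma/q^2)$. So over $P$ the correspondence is the restriction of a symmetry $g_P$ of
the regular $q$-gon. At a pin, $g_P(1)=\zeta^\alpha$. For $\omega\in\{1,\mathrm i\}$, compare the distance
from $(P,\sigma w_P)$ to $(P',\sigma w_{P'}\omega)$ with that between their images. Both are at most
$1.1|P-P'|$, so
\[
|\langle g_{P'}(1)-g_P(1),g_{P'}(\omega)\rangle|
=|\langle1,\omega\rangle-\langle g_P(1),g_{P'}(\omega)\rangle|\le1.1\,\lambda(P,P')\Dist(R)/\sigma^2 .
\]
Hence $|g_P(1)-g_{P'}(1)|\le\frac{\gamma}{2q}\lambda(P,P')\,|\zeta-1|$. By (i), the root of unity
$g_P(1)$ is constant on each class. By (ii), its values at adjacent vertices are joined by an arc of
length at most $\frac\pi2\cdot\frac\gamma2\cdot\frac{2\pi}q<\gamma\cdot\frac{2\pi}q$. This contradicts
Lemma~\ref{lem:winding}.

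The gap is $\gamma/4=\sqrt\Gamma/16$, and $n=m^{O(1)}$.
\end{proof}

\section{Frames and radii}
\label{sec:frame}

From now on $d\in\{2,3\}$; subsets of the line are treated as planar. Let $R^*$ be an optimal
correspondence and $\mu=\Dist(R^*)$. Two points paired by $R^*$ are \emph{partners}. The case $\mu=0$ is
congruence, which is tested by trying all images of an affine basis. Otherwise $\mu$ is one of $O(n^4)$
known numbers. We try them all and rescale, so that in the analysis $\mu=1$.

Write a point as $(\pi,h)\in\R\times\R^{d-1}$, and call $h$ its \emph{height}. We may choose
coordinates separately on $X$ and $Y$ so that
\begin{equation}
\label{eq:frame}
|\pi(x)-\pi(y)|\le7\qquad\text{for all }(x,y)\in R^*.
\end{equation}
If $D<2$, put one point of each set at the origin. Otherwise say $D=\diam X$. Take the origin and first
axis from a diameter pair $x_\ell,x_r$ in $X$, and from partners of these points in $Y$. Then
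$\pi(x)=(|x-x_\ell|^2-|x-x_r|^2+D^2)/(2D)$. Changing each of the three distances by at most $1$ changes
this expression by at most $6.5$. This is \citet[Lemma~3.1(i)]{Majhi2026} with $\nu_0=\frac12$, whose
calculation does not involve the dimension.

The algorithms try all $O(n^2)$ frames, abandon a guess if a step fails, and return the best
correspondence found. It suffices to analyze the correct guess. For $(x,y),(x',y')\in R^*$,
Pythagoras and \eqref{eq:frame} give
\begin{equation}
\label{eq:height}
|h(x)-h(x')|^2-|h(y)-h(y')|^2=O(1+|x-x'|).
\end{equation}

The following quantity takes the place of Majhi's window length. The \emph{radius} of $z\in X$ is
\[
\rho(z):=\max_{w\in X}\bigl(|h(w)-h(z)|-|\pi(w)-\pi(z)|\bigr)\ge0,
\]
and radii in $Y$ are defined in the same way. Let $V$ be the disjoint union of $X$ and $Y$.

\begin{lemma}[Radii]
\label{lem:radius}
The radius is $2$-Lipschitz on each set. For $z,w$ in the same set,
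\[
|h(w)-h(z)|\le\rho(z)+|\pi(w)-\pi(z)|,\qquad \rho(w)\le2\rho(z)+2|\pi(w)-\pi(z)| .
\]
The radii of partners differ by $O(1)$.
\end{lemma}

\begin{proof}
The Lipschitz bound and the first inequality follow from the definition. The second follows by
applying the first twice. If $w$ attains $\rho(z)$, then $L:=|h(w)-h(z)|\ge|\pi(w)-\pi(z)|$. By
\eqref{eq:height}, partners of $z$ and $w$ have heights at distance $L+O(1)$. So a partner of $z$ has
radius at least $\rho(z)-O(1)$. The reverse bound is symmetric.
\end{proof}

\section{Boxes, packing and the planar scheme}
\label{sec:plane}

Let $d=2$. We find a correspondence of distortion $1+O(\varepsilon)$ for sufficiently small
$\varepsilon$. The constants in $O(\cdot)$ are absolute, and those in $O_\varepsilon(\cdot)$ are
polynomial in $1/\varepsilon$.

\paragraph{Boxes.}
View a pair $p=(x,y)$ as a vector in $\R^4$, with coordinates
\[
\xi_1=\pi(x)+\pi(y),\quad \xi_2=\pi(x)-\pi(y),\quad \xi_3=h(x)+h(y),\quad \xi_4=h(x)-h(y).
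\]
Balls in $\R^4$ refer to the norm $\|p\|=\max_k|\xi_k(p)|$, which satisfies
$\|p\|\le|x|+|y|\le2\|p\|$. For $q=(x',y')\ne p$,
\begin{equation}
\label{eq:quotient}
\dis(p,q)=\frac{|(\xi_1\xi_2+\xi_3\xi_4)(p-q)|}{|x-x'|+|y-y'|}.
\end{equation}
For $p,q\in R^*$ we have $|\xi_2(p-q)|\le14$ by \eqref{eq:frame}, and hence
$|(\xi_3\xi_4)(p-q)|\le16\|p-q\|$. For $p\in R^*$ and real $r\ge1$ define
\[
\ell_k(p,r):=\max\Bigl\{1,\ \max_{q\in R^*}\frac{r\,|\xi_k(q-p)|}{r+\|q-p\|}\Bigr\}.
\]
This measures the range of $\xi_k$ near $p$, with distant pairs discounted.

\begin{lemma}[Ranges]
\label{lem:ranges}
For $p,q\in R^*$ and $r\ge1$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\ell_k(p,r)$ is nondecreasing in $r$, is at most $r$, and satisfies $\ell_k(p,2r)\le2\ell_k(p,r)$;
\item if $\|p-q\|\le Cr$, then $|\xi_k(q-p)|\le(C+1)\ell_k(p,r)$ and $\ell_k(q,r)\le(2C+2)\ell_k(p,r)$;
\item $\ell_2(p,r)\le14$ and $\ell_3(p,r)\,\ell_4(p,r)\le80r$.
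\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) and the first claims of (ii) and (iii) are immediate. For $q'\in R^*$, passing through $p$
gives $|\xi_k(q'-q)|\le\ell_k(p,r)(2+2C+\|q'-q\|/r)$, which finishes (ii).

For the product we may assume that both factors exceed $1$ and are attained at $q$ and $q'$. Let $(a,b)$
and $(a',b')$ be the values of $(\xi_3,\xi_4)$ at $q-p$ and $q'-p$. Put $m=1+\|q-p\|/r$ and
$m'=1+\|q'-p\|/r$, so that the product is $|ab'|/(mm')$. We know that
\[
|ab|\le16rm,\qquad |a'b'|\le16rm',\qquad |(a-a')(b-b')|\le16r(m+m').
\]
Thus $|ab'+a'b|\le64rmm'$ and $\min(|ab'|,|a'b|)\le16r\sqrt{mm'}$. Together these give
$|ab'|\le80rmm'$.
\end{proof}

A \emph{scale} is one of the numbers $1,2,4,\dots$. For a scale $r$, let $B(p,r)$ be the product of
half-open dyadic intervals that contains $p$ and whose $k$th side has length in
$(\varepsilon\ell_k(p,r)/2,\ \varepsilon\ell_k(p,r)]$. By Lemma~\ref{lem:ranges}(i), $B(p,r)$ is a
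\emph{child} of $B(p,2r)$: each side is either kept or replaced by one of its halves. A box has $81$
children. By Lemma~\ref{lem:ranges}(ii),
\begin{equation}
\label{eq:fewboxes}
\text{the pairs of $R^*$ in a ball of radius $2r$ have $O_\varepsilon(1)$ distinct boxes at scale $r$.}
\end{equation}

\begin{lemma}[Separated boxes]
\label{lem:far}
Let $p,q\in R^*$, and let $r,r'=O(1+\|p-q\|)$ be scales. Then $\dis(p',q')\le1+O(\varepsilon)$ for all
$p'\in B(p,r)$ and $q'\in B(q,r')$.
\end{lemma}

\begin{proof}
By nesting we may assume $r=r'=\Theta(1+\|p-q\|)$. If $\|p-q\|\le1$, both boxes have diameter
$O(\varepsilon)$ and we are done. Otherwise write $\ell_k=\ell_k(p,r)$. By Lemma~\ref{lem:ranges}(ii),
$\xi_k(p-q)=O(\ell_k)$, and $\xi_k(p'-q')$ differs from it by $O(\varepsilon\ell_k)$. The numerator of
\eqref{eq:quotient} therefore changes by
$O(\varepsilon(\ell_1\ell_2+\ell_3\ell_4))=O(\varepsilon r)$. The denominator is $\Theta(r)$ and changes
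by $O(\varepsilon r)$.
\end{proof}

\paragraph{Packing.}
Let $C_1$ be a sufficiently large absolute constant.

\begin{definition}[Quiet and active pairs]
A pair $p\in R^*$ is \emph{quiet} at scale $r$ if the union of the boxes $B(q,r)$, over $q\in R^*$ with
$\|q-p\|\le r$, has distortion at most $1+C_1\varepsilon$. Otherwise it is \emph{active} at scale $r$.
\end{definition}

Every pair is quiet at scale $1$. A planar region of size $s$ can contain about $(s/r)^2$ points that are
$r$-separated. The next lemma shows that active pairs are much sparser. Its last step is a discrete form
of the classical fact that a set avoiding a cone of directions lies on a Lipschitz graph.

\begin{lemma}[Packing]
\label{lem:packing}
For $s\ge r$, the pairs that are active at scale $r$ and lie in a ball of radius $s$ can be covered by
$O_\varepsilon(s/r)$ balls of radius $r$.
\end{lemma}

\begin{proof}
It suffices to bound the size of an $r$-separated set $Z$ of such pairs. For $p=(x,y)$ put
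$\pi(p)=\pi(x)$ and $m(p)=\min\{s,\max\{r,\rho(x)\}\}$.

\emph{Step 1: grouping.} Repeatedly take a remaining $c\in Z$ with largest $m(c)$, and remove the group
$Z_c$ of remaining pairs with $|\pi(p)-\pi(c)|\le m(c)$. The intervals of length $m(c)$ centered at
$\pi(c)$ are disjoint, so $\sum_cm(c)=O(s)$. Fix $c=(x,y)$ and write $m=m(c)$. We show that
$|Z_c|=O_\varepsilon(m/r)$. The group has diameter $O(m)$: this is clear if $m=s$, and follows from
Lemma~\ref{lem:radius} otherwise. If $m=r$, a volume bound finishes the proof. So assume $r<m\le\rho(x)$.

\emph{Step 2: bounded displacements.} Let $x'$ attain $\rho(x)$, and let $q\in R^*$ contain $x'$. Put
$L=|h(x')-h(x)|\ge m$. Then $\|q-c\|=O(L)$, and one of $|\xi_3(q-c)|,|\xi_4(q-c)|$ is at least $L$. So one
of $\ell_3(c,m),\ell_4(c,m)$ is $\Omega(m)$, and by Lemma~\ref{lem:ranges}(iii) the other is $O(1)$.
Reflecting $Y$ exchanges $\xi_3$ and $\xi_4$, so we may assume $\ell_4(c,m)=O(1)$.

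Let $u=(\xi_2,\xi_4)$, the first component of a pair minus its second. Always $\dis(p,q)\le|u(p)-u(q)|$.
Let $q\in R^*$ be within $r$ of $Z_c$. By Lemma~\ref{lem:ranges}, $|u(q)-u(c)|=O(1)$, and $u$ varies by at
most $C_2\varepsilon$ on $B(q,r)$. Here $C_2$ is absolute and does not depend on $C_1$. Take
$C_1\ge2C_2+3$. Since each $p\in Z_c$ is active, there are $q_p,q'_p\in R^*$ within $r$ of $p$ with
\[
|u(q_p)-u(q'_p)|>1+3\varepsilon .
\]

\emph{Step 3: a forbidden direction.} Color $p$ by the cells containing $u(q_p)$ and $u(q'_p)$ in a grid
whose cells have diameter $\varepsilon/2$. There are $O_\varepsilon(1)$ colors. For each color there is a
vector $w$, with $1+3\varepsilon<|w|=O(1)$, such that $u(q_p)-u(q'_{\tilde p})$ is within $\varepsilon$ of
$w$ for all $p,\tilde p$ of that color. Let $z$ be the difference of the first components of $q_p$ and
$q'_{\tilde p}$. Both pairs belong to $R^*$, so
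\[
\bigl||z|-|z-w|\bigr|\le1+\varepsilon .
\]
Suppose the first components of $p$ and $\tilde p$ lie in one strip of width $r$ parallel to $w$. Then the
component of $z$ orthogonal to $w$ is $O(r)$, and the left side is at least $|w|-O(r/|z|)$. This forces
$|z|=O(r/\varepsilon)$, and hence $\|p-\tilde p\|=O(r/\varepsilon)$. Each strip thus accounts for
$O_\varepsilon(1)$ pairs of the color, and $O(m/r)$ strips suffice.
\end{proof}

\paragraph{A common chart.}
A subproblem must specify which points of both sets it covers, although the local reflections are
unknown. We therefore cut in a chart that forgets them. For $v\in V$ put $\Phi(v)=(\pi(v),\rho(v))$, and
fix a pair $p_v\in R^*$ containing $v$.

\begin{lemma}[Chart]
\label{lem:chart}
For $v,w\in V$ we have $|\Phi(v)-\Phi(w)|=O(1+\|p_v-p_w\|)$. If $W\subseteq V$, $r\ge1$ and
$\diam\Phi(W)=O(r)$, then $\{p_v:v\in W\}$ is covered by $O(1)$ balls of radius $r$.
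\end{lemma}

\begin{proof}
The map $\Phi$ is Lipschitz on $X$ and changes by $O(1)$ between partners. This gives the first claim.
The functions $U(t)=\max_{x\in X}(h(x)-|\pi(x)-t|)$ and $L(t)=\min_{x\in X}(h(x)+|\pi(x)-t|)$ are
$1$-Lipschitz, and $\rho=\max\{U(\pi)-h,\ h-L(\pi)\}$ on $X$. So $h$ equals $U(\pi)-\rho$ or
$L(\pi)+\rho$. The first components of the pairs $p_v$, $v\in W$, therefore lie in two sets of diameter
$O(r)$. Since $\Dist(R^*)=1$, so do the pairs.
\end{proof}

Choose a scale $s_0=O(1+D)$ with $s_0\ge\diam\Phi(V)$. Let $A_0$ be an axis-parallel square of side $3s_0$
containing $\Phi(V)$ at distance at least $s_0$ from its boundary. For an axis-parallel rectangle $A$,
write $s(A)$ for the length of its longer side and $V_A=\Phi^{-1}(A)$. For a segment $\sigma$, let
$\nu(\sigma,r)$ be the least number of balls of radius $r$ covering
\[
\{p_v:\ p_v\text{ is active at scale }r,\ \dist(\Phi(v),\sigma)<r\}.
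\]

\begin{lemma}[Cuts]
\label{lem:cuts}
The square $A_0$ can be cut recursively in two, down to rectangles with $s(A)\le1$, so that every side
$\sigma$ of every rectangle $A$ that occurs satisfies $\sum_{r\le s(A)}\nu(\sigma,r)=O_\varepsilon(\log n)$.
The sum is over scales.
\end{lemma}

\begin{proof}
For $A_0$ only the scale $2s_0$ contributes, and it contributes $O(1)$. Given $A$ with $s=s(A)>1$, cut it
by a segment $\sigma$ perpendicular to a longer side, at a uniformly random position in the middle third.
Fix a scale $r\le s$. By Lemmas~\ref{lem:packing} and~\ref{lem:chart}, the active pairs $p_v$ with
$\dist(\Phi(v),A)\le s$ are covered by $O_\varepsilon(\min\{s/r,n\})$ balls of radius $r$. The points
$\Phi(v)$ belonging to one ball form a set of diameter $O(r)$, which $\sigma$ approaches within $r$ with
probability $O(r/s)$. The expected sum is thus
\[
O_\varepsilon\Bigl(\sum_{r\le s}\min\{1,nr/s\}\Bigr)=O_\varepsilon(\log n).
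\]
Choose a cut that meets this bound and avoids $\Phi(V)$. The other sides of the two pieces lie in sides of
$A$ and inherit their bounds, so the constant does not grow. Each cut shortens a longer side by at least
a third, so the process ends.
\end{proof}

\paragraph{The algorithm.}
Let $M=O_\varepsilon(1)$ be sufficiently large. Consider forests of boxes with at most $M$ roots and
$M\log n$ nodes, in which every other node is a child of its parent in the sense above. Each root must be
a dyadic box that meets $X\times Y$ and has side lengths in $[\varepsilon/2,3s_0]$. Let $\mathcal H$
consist of all sets obtained by intersecting $X\times Y$ with the union of some nodes of such a forest.

There are $O(n^2\log^4(s_0/\varepsilon))$ possible roots. Given the roots, the shape of the forest, the
children and the chosen nodes take $O(M\log n)$ bits to describe. So $\mathcal H$ can be listed in
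$(n\log(2+D))^{O_\varepsilon(1)}$ operations. Let $\mathcal W$ be the family of the $O(n^4)$ sets $V_A$.
Put $\theta=1+C_3\varepsilon$, for a sufficiently large absolute constant $C_3$.

\begin{algorithm}[ht]
\caption{The planar scheme, for one guess of $\mu$ and one frame}
\label{alg:plane}
\begin{algorithmic}[1]
\For{each $(W,H)\in\mathcal W\times\mathcal H$}
\If{every point of $W$ occurs in $H$ and $\Dist(H)\le\theta$} $R(W,H)\gets H$ \EndIf
\EndFor
\Repeat
\For{each undefined entry $R(W,H)$ and defined entries $R_i=R(W_i,H_i)$, $i=1,2$}
\If{$W=W_1\cup W_2$, $H_1\cup H_2\subseteq H$ and $\Dist(R_1\cup R_2)\le\theta$}
\State $R(W,H)\gets R_1\cup R_2$
\EndIf
\EndFor
\Until{no new entry is defined}
\State \Return any defined entry $R(V,H)$
\end{algorithmic}
\end{algorithm}

\begin{theorem}[An approximation scheme in the plane]
\label{thm:plane}
At the correct guess and frame, Algorithm~\ref{alg:plane} returns a correspondence of distortion at most
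$1+C_3\varepsilon$. All guesses together take
$(n\log(2+D/\delta_{\min}))^{O_\varepsilon(1)}$ operations.
\end{theorem}

\begin{proof}
\emph{Output and time.} A defined entry $R(W,H)$ lies in $H$, covers $W$, and has distortion at most
$\theta$. The running time is polynomial in the size of the table, and every guess of $\mu$ is at least
$\delta_{\min}$. It remains to show that some $R(V,H)$ becomes defined.

For a rectangle $A$ from Lemma~\ref{lem:cuts} and $v\in V_A$, let $r_A(v)$ be the largest scale
$r\le\max\{1,s(A)\}$ such that $p_v$ is quiet at scale $r$ or $r\le\dist(\Phi(v),\partial A)$. Put
\[
H_A:=(X\times Y)\cap\bigcup_{v\in V_A}B(p_v,r_A(v)).
\]

\emph{The set $H_A$ belongs to $\mathcal H$.} Let $r^*$ be the largest scale at most $\max\{1,s(A)\}$. At
each scale $r\le r^*$, take as nodes the distinct boxes $B(p_v,r)$ with $v\in V_A$ and $r_A(v)\le r$. Each
node below scale $r^*$ is a child of a node at the next scale; choose one as its parent. There are
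$O_\varepsilon(1)$ roots, by Lemma~\ref{lem:chart} and \eqref{eq:fewboxes}. If $r_A(v)\le r<r^*$, then $p_v$
is active at scale $2r$ and $\dist(\Phi(v),\partial A)<2r$. So scale $r$ has
$O_\varepsilon(\sum_\sigma\nu(\sigma,2r))$ nodes, where $\sigma$ runs over the sides of $A$.
Lemma~\ref{lem:cuts} bounds the total by $O_\varepsilon(\log n)$.

\emph{The entry $R(V_A,H_A)$ becomes defined.} We use induction from the leaves. At a leaf all scales
equal $1$, so $\Dist(H_A)\le\theta$ by Lemma~\ref{lem:far}.

Let $A$ be cut into $A_1,A_2$. Since $r_{A_i}\le r_A$ on $V_{A_i}$, we have
$H_{A_1}\cup H_{A_2}\subseteq H_A$. Take $v\in V_{A_1}$ and $w\in V_{A_2}$, say with
$r:=r_{A_1}(v)\ge r_{A_2}(w)$. If $p_v$ is quiet at scale $r$ and $\|p_v-p_w\|\le r$, then $\dis\le\theta$
between their two boxes by the definition of quietness. Otherwise either $r<\|p_v-p_w\|$, or
\[
r\le\dist(\Phi(v),\partial A_1)\le|\Phi(v)-\Phi(w)|=O(1+\|p_v-p_w\|).
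\]
In both cases Lemma~\ref{lem:far} gives the same conclusion. Hence $\dis\le\theta$ on
$H_{A_1}\times H_{A_2}$, and whichever relations were stored for the two pieces can be combined.
\end{proof}

Rescaling $\varepsilon$ and adding Theorem~\ref{thm:hard23} proves Theorem~\ref{thm:main}(a).

\section{Blocks and sites in space}
\label{sec:blocks}

Let $d=3$, so that heights lie in $\R^2$. We now seek distortion $O(1)$. Fix a sufficiently small
absolute constant $\eta>0$, and then a sufficiently large one $\rho_0$. Call $z\in V$ \emph{small} if
$\rho(z)\le\rho_0$. We describe the constructions for $z\in X$. For $z\in Y$, exchange the two sets and
invert the resulting maps.

\paragraph{Slices.}
Suppose $z$ is not small, and write $t=\pi(z)$ and $\rho=\rho(z)$. Its \emph{slice} is
\[
K_X:=\Bigl\{\sum_{x\in X}\alpha_xh(x):\ \alpha_x\ge0,\ \sum_x\alpha_x=1,\
\sum_x\alpha_x|\pi(x)-t|\le\rho\Bigr\}.
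\]
Define $K_Y$ likewise, with the same $t$ and $\rho$. These convex polygons are computable in polynomial
time, since an extreme $\alpha$ has at most two nonzero entries. Each contains the heights of the points
of its set with $|\pi-t|\le\rho$. Moreover $\Delta:=\diam K_X\in[\rho,4\rho]$. The upper bound follows from
Lemma~\ref{lem:radius}. For the lower bound, mix $z$ with a point $w$ attaining $\rho(z)$, giving $w$ the
weight $\min\{1,\rho/|\pi(w)-t|\}$.

An \emph{average} is a pair $(u,v)=\mathbb E\,(h(x),h(y))$, where $(x,y)$ is drawn from some distribution
on $R^*$. Its \emph{reach} from $z$ is $\rho+\mathbb E|\pi(x)-t|$.

\begin{lemma}[Averages]
\label{lem:averages}
If $(u,v)$ and $(u',v')$ are within $O(1)$ of averages of reach at most $L$, then $|u-u'|$ and $|v-v'|$ are
$O(L)$, and
\begin{equation}
\label{eq:averages}
|u-u'|^2-|v-v'|^2=O(L).
\end{equation}
There is a correspondence $S$ between $K_X$ and $K_Y$ whose pairs are within $O(1)$ of averages of reach
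$O(\rho)$.
\end{lemma}

\begin{proof}
The bounds $O(L)$ on the distances follow from Lemma~\ref{lem:radius}. It therefore suffices to prove
\eqref{eq:averages} for exact averages. For independent random vectors $U,U'$ with independent copies
$\tilde U,\tilde U'$,
\[
|\mathbb EU-\mathbb EU'|^2=\mathbb E|U-U'|^2-\tfrac12\mathbb E|U-\tilde U|^2-\tfrac12\mathbb E|U'-\tilde U'|^2 .
\]
Apply this to the heights in both sets and subtract. Then use \eqref{eq:height} together with
$|x-x'|=O(\rho+|\pi(x)-t|+|\pi(x')-t|)$.

By choosing partners, a point of either slice lifts to an average. Its other component satisfies the
defining inequality of the other slice with $\rho+7$ in place of $\rho$. Mixing in $z$ or its partner with
weight $7/\rho$ restores that inequality, and moves the component by $O(1)$.
\end{proof}

Fix a diameter segment of $K_X$. Call $z$ \emph{flat} if $K_X$ lies within $\eta\Delta$ of that segment,
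and \emph{round} otherwise. We treat the two cases in turn.

\begin{definition}[Blocks]
A \emph{block} $\beta$ consists of two tuples $(a_1,\dots,a_k)$ and $(b_1,\dots,b_k)$, with $1\le k\le4$, of
points in one plane $\{\pi=t_\beta\}\subset\R^3$. A permutation $\tau\in S_k$ \emph{selects} the pairs
$(a_j,b_{\tau(j)})$.
\end{definition}

\begin{lemma}[Small and flat points]
\label{lem:flat}
If $z\in X$ is small or flat, one can compute a block such that $z$ is within $O(1)$ of some $a_j$, and
some permutation selects only pairs within $O(1)$ of $R^*$.
\end{lemma}

\begin{proof}
It suffices to find entries with $\pi=\pi(z)+O(1)$ and project them to the plane $\{\pi=\pi(z)\}$. If $z$
is small, take $z$ and any $y\in Y$ with $|\pi(y)-\pi(z)|\le7$. By Lemma~\ref{lem:radius}, $y$ is within
$O(1)$ of a partner of $z$.

Let $z$ be flat. In the rest of the proof, implied constants do not depend on $\eta$ or $\rho_0$. Fix a
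diameter segment of $K_Y$ too, and call the endpoints of the two segments \emph{ends}. By
\eqref{eq:averages}, $S$ changes distances by $O(\sqrt\rho)$, which is below $\eta\Delta$, and it changes
distances of order $\Delta$ by $O(1)$. Compare the diameter segment of $K_X$ with the segment joining
$S$-partners of its ends. By \eqref{eq:averages} again, $S$ changes positions along the segment by $O(1)$
and squared distances from its line by $O(\rho)$. So $K_Y$ lies within $O(\eta\Delta)$ of the second
segment. It follows that each end $a$ of $K_X$ has a \emph{matching} end $a'$ of $K_Y$ within
$O(\eta\Delta)$ of its $S$-partners, and that $K_Y$ lies within $O(\eta\Delta)$ of its own diameter
segment. The algorithm will not need to know the matching.

\emph{Step 1: a second coordinate.} Let $a$ be an end of $K_Z$, where $Z\in\{X,Y\}$, and let $e$ be the unit
vector toward the other end. Define
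\begin{align*}
W_a&=\{w\in Z:\ |\pi(w)-t|\le\rho,\ |h(w)-a|\ge\Delta/4\},\\
E_a(w)&=\max\{|h(w)-u|:\ u\in K_Z,\ \langle u-a,e\rangle\le\Delta/10\},\qquad \Psi_a=(\pi,E_a).
\end{align*}
For $w\in W_a$, flatness puts a maximizing $u$ within $O(\eta\Delta)$ of $a$. Thus $h(w)-u$ has direction
$e+O(\eta)$. Convexity of the norm, applied at $w$ and at $w'\in W_a$, gives
\[
E_a(w')-E_a(w)=\langle h(w')-h(w),e\rangle+O(\eta|w'-w|).
\]
Put $\mathbf n=(0,e^\perp)$. If $w\ne w'$ and $|\Psi_a(w')-\Psi_a(w)|\le|w'-w|/10$, it follows that $w'-w$
makes an angle at most $1/9$ with $\pm\mathbf n$. By flatness, $|w'-w|=O(\eta\Delta)$ in that case.

\emph{Step 2: a third coordinate.} On $W_a$ put
\[
F_a(w)=\max_{w'\in W_a}\bigl(|w'-w|-10\,|\Psi_a(w')-\Psi_a(w)|\bigr),\qquad I_a=(\Psi_a,F_a).
\]
Since $F_a\ge0$, a maximizer either equals $w$ or satisfies the last condition of Step~1.

We claim that among three points whose values of $I_a$ are pairwise within $\delta>0$, two are within
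$20\delta$. If not, all their differences make angles at most $1/9$ with $\pm\mathbf n$. Let $w$ be the
middle point in the direction $\mathbf n$, and let $w'$ attain $F_a(w)$. Of the other two points, let $w''$
be on the side of $w$ opposite to $w'$; either will do if $w'=w$. Then
$|w''-w'|\ge|w-w'|+\cos(\frac29)|w''-w|$. Hence $F_a(w'')\ge F_a(w)+18\delta-10\delta$, a contradiction.

\emph{Step 3: invariance.} Call $w\in W_a$ \emph{central} if $|\pi(w)-t|\le\rho/2$ and
$E_a(w)\ge\Delta/3$. Let $a,a'$ be matching ends, and let $(x,y)\in R^*$ have $x$ central for $a$ or $y$
central for $a'$. Consider any $(x',y')\in R^*$ within $O(\eta\Delta)$ of $(x,y)$. Both points have
$|\pi-t|\le\rho$, and their heights form an average of reach $O(\rho)$. By \eqref{eq:averages}, both
$|h(x')-a|$ and $|h(y')-a'|$ are at least $\Delta/3-O(\eta\Delta)$. So $x'\in W_a$ and $y'\in W_{a'}$.

An $S$-partner of a maximizer for $E_a(x')$ lies within $O(\eta\Delta)$ of $a'$, so it is eligible in
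$E_{a'}(y')$. The converse holds too. Hence $\Psi_a(x')=\Psi_{a'}(y')+O(1)$. This applies to $(x,y)$ and,
by Steps~1 and~2, to pairs containing maximizers for $F_a(x)$ and $F_{a'}(y)$. Therefore
$|I_a(x)-I_{a'}(y)|\le c_1$ for an absolute constant $c_1$.

\emph{Step 4: the block.} Choose an end $a$ of $K_X$ with $|h(z)-a|\ge\Delta/2$, and put $\omega=I_a(z)$.
For $j=0,\dots,4$, let $Z=X$ if $j$ is even and $Z=Y$ if $j$ is odd, and define
\[
O_j=\{w:\ w\in W_b\text{ and }|I_b(w)-\omega|\le jc_1\text{ for some end $b$ of }K_Z\}.
\]
These points are central because $\rho_0$ is large. By Step~3, partners of points of $O_j$ lie in
$O_{j+1}$ for $j\le3$. Put $\sigma_j=160c_1+4-j$. Let $P_j$ be a largest subset of $O_j$ whose pairwise
distances exceed $\sigma_j$. Step~2 gives $|P_j|\le4$, so $P_j$ can be found by enumeration. Choosing
partners shows that $1\le|P_0|\le\dots\le|P_4|$. So $|P_j|=|P_{j+1}|$ for some $j$, and these two sets are
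our tuples. Since $z\in O_i$ for every even $i$, maximality puts $z$ within $O(1)$ of the tuple in $X$.

Let $P'\subseteq O_{j+1}$ consist of one partner of each point of $P_j$. Join points of $P'$ and $P_{j+1}$
at distance at most $\sigma_{j+1}$. If a subset of $P'$ had fewer neighbors than elements, exchanging it
for those neighbors would enlarge $P_{j+1}$. By Hall's theorem there is a perfect matching, and it gives
the required permutation.
\end{proof}

For a round point, let $c,c'$ be the area centroids of $K_X,K_Y$. For an orthogonal map
$g\in\mathrm O(2)$, define the isometry $T_g(s,u)=(s,\,c'+g(u-c))$ of $\R^3$. The next lemma is a form of
the rigidity of thick sets \citep[Theorem~3.3]{ATV2001}, with a computable center and with control of
distant points.

\begin{lemma}[Round points]
\label{lem:round}
If $z$ is round, both slices contain discs of radius $\Omega(\rho)$, and $(c,c')$ is within $O(1)$ of an
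average of reach $O(\rho)$. One can compute a list of $O(n^2)$ orthogonal maps containing a $g^*$ with
\begin{equation}
\label{eq:round}
|g^*(u-c)-(v-c')|=O(L/\rho)\qquad\text{for every average $(u,v)$ of reach $L$.}
\end{equation}
\end{lemma}

\begin{proof}
The slice $K_X$ contains a triangle with longest side $\Delta$ and altitude above $\eta\Delta$ on that
side. So it contains a disc of radius $r=\eta\rho/3$, with center $u_0$ say. Lift $u_0$ and
$u_k=u_0+re_k$, $k=1,2$, to averages $(u_k,v_k)$ of reach at most $2\rho$. Polarizing
\eqref{eq:averages} gives
\[
\langle v_k-v_0,v-v_0\rangle=r\langle e_k,u-u_0\rangle+O(L).
\]
In particular, the Gram matrix of the vectors $(v_k-v_0)/r$ is $I+O(1/\rho)$. So they equal
$ge_k+O(1/\rho)$ for some $g\in\mathrm O(2)$. As $|v-v_0|=O(L)$, we obtain
$v-v_0=g(u-u_0)+O(L/\rho)$.

By Lemma~\ref{lem:averages}, the map $u\mapsto v_0+g(u-u_0)$ carries $K_X$ to within Hausdorff distance
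$O(1)$ of $K_Y$. Thus $K_Y$ also contains a disc of radius $\Omega(\rho)$. The two convex sets have diameter
$O(\rho)$ and area $\Omega(\rho^2)$, and their symmetric difference has area $O(\rho)$. Their centroids
therefore differ by $O(1)$. This proves \eqref{eq:round} for $g$. Applying it to a lift of $c$ proves the
claim about $(c,c')$.

Let $w$ attain $\rho(z)$, so that $L:=|h(w)-h(z)|=\rho+|\pi(w)-t|$. For all $y,y'\in Y$ of different
heights, list the two orthogonal maps sending the direction of $h(w)-h(z)$ to that of $h(y')-h(y)$. For
partners $y,y'$ of $z,w$ we have $h(y')-h(y)=g(h(w)-h(z))+O(L/\rho)$. So a listed map $g^*$ is within
$O(1/\rho)$ of $g$ in operator norm. Since $|u-c|$ is at most a constant times the reach, $g^*$ also
satisfies \eqref{eq:round}.
\end{proof}

\paragraph{Sites and constraints.}
Scan the round points of $V$ in order of decreasing radius. Keep a point as a \emph{site} unless it
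satisfies $|\pi-t_i|\le\rho_i/4$ for a site $i$ already kept. Here and below, the subscript $i$ marks the
data of site $i$. Distinct sites satisfy $|t_i-t_j|>\max\{\rho_i,\rho_j\}/4$. Put
\begin{gather*}
o_i=(t_i,c_i),\qquad o_i'=(t_i,c_i'),\qquad \Omega_i=\{\xi\in\R^3:|\pi(\xi)-t_i|\ge\rho_i\},\\
Z_i=\{\xi\in\R^3:|\pi(\xi)-t_i|\le\rho_i/4,\ |h(\xi)-c_i|\le5\rho_i\}.
\end{gather*}
Both slices have diameter at most $5\rho_i$. So the points of $X$ with $|\pi-t_i|\le\rho_i/4$ lie in $Z_i$,
and those of $Y$ lie in $T_{i,g}Z_i$ for every $g$.

Take the blocks of all small and flat points of $V$. Add, for each site, a \emph{center block} with the
single pair $(o_i,o_i')$. Let $w_i$ be $\rho_i$ rounded down to a power of $4$, and set
\[
\lambda_{ij}=\frac{|t_i-t_j|}{w_iw_j},\qquad m_{i\beta}=1+\frac{|t_i-t_\beta|}{\rho_i}.
\]
The unknowns are a permutation $\tau_\beta$ for each block and a map $g_i\in\mathrm O(2)$ for each site.
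Write $T_i=T_{i,g_i}$. The constraints with \emph{tolerance} $\kappa$ are as follows.
\begin{enumerate}[label=(C\arabic*),leftmargin=*]
\item Any two selected pairs have $\dis\le\kappa$.
\item $|T_ia-b|\le\kappa m_{i\beta}$ for each site $i$ and each selected pair $(a,b)$ of each block $\beta$.
\item The Hausdorff distance between $T_iX\cup\Omega_i$ and $Y\cup\Omega_i$ is at most $\kappa$.
\item $\|g_i-g_j\|\le\kappa\lambda_{ij}$ in operator norm, for all sites $i,j$.
\end{enumerate}

\begin{lemma}[The constraint system]
\label{lem:system}
There is a solution of tolerance $\kappa_0$, an absolute constant, in which every $g_i$ belongs to the list
of Lemma~\ref{lem:round}. From any solution of tolerance $O(1)$ one can compute a correspondence of
distortion $O(1)$.
\end{lemma}

\begin{proof}
\emph{Existence.} Use the permutations of Lemma~\ref{lem:flat} and the maps $g_i^*$. An average of reach
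$O(\rho_j)$ from site $j$ has reach $O(|t_i-t_j|)$ from any other site $i$. So the heights of every
selected pair of every block $\beta$ are within $O(1)$ of an average of reach $O(\rho_im_{i\beta})$ from
$i$. Now \eqref{eq:round} gives (C2). Applied to single pairs of $R^*$, it gives (C3). It also shows that
$T_i$ and $T_j$ agree up to $O(|t_i-t_j|/\rho_i)$ on heights in the slice $K_X$ of site $j$. That slice
contains a disc of radius $\Omega(\rho_j)$, which gives (C4).

Condition (C1) is clear unless one pair is some $(o_i,o_i')$. Let the other belong to $\beta$, and put
$L=|t_i-t_\beta|$. If $L\le\rho_i$, use (C2) and $T_io_i=o_i'$. Otherwise the two distances are at least
$L$, and their squares differ by $O(L)$ by \eqref{eq:averages}.

\emph{Distortion.} Take any solution of tolerance $O(1)$. We use the following observation. Suppose a pair
$(a,b)$ has $\dis=O(1)$ with $(o_i,o_i')$, and $|T_ia-b|=O(L/\rho_i)$ for $L=\rho_i+|a-o_i|$. Then it has
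$\dis=O(1)$ with $(\xi,T_i\xi)$ for every $\xi\in Z_i$. To see this, put $\tilde a=T_i^{-1}b$. If
$|a-o_i|\le12\rho_i$, then $|a-\tilde a|=O(1)$. Otherwise $|\xi-a|\ge L/3$, while
\[
|\xi-a|^2-|\xi-\tilde a|^2=|o_i-a|^2-|o_i-\tilde a|^2-2\langle\xi-o_i,\,a-\tilde a\rangle=O(L).
\]

Let $\tilde R$ consist of the selected pairs and all pairs $(\xi,T_i\xi)$ with $\xi\in Z_i$. By (C1) and
(C2), the observation applies to every selected pair. In particular, for $a\in Z_j$ and $j\ne i$, the pair
$(a,T_ja)$ has $\dis=O(1)$ with $(o_i,o_i')$. Lemma~\ref{lem:radius} gives
\[
\rho_j\le2\rho_i+2|t_i-t_j|+O(1)\le2L+\rho_j/2+O(1).
\]
So $\rho_j$ and $|t_i-t_j|$ are $O(L)$. By (C2) and (C4),
\[
|T_ia-T_ja|\le|T_io_j-o_j'|+5\rho_j\|g_i-g_j\|=O(L/\rho_i).
\]
The observation thus applies to $(a,T_ja)$ as well. Hence $\Dist(\tilde R)=O(1)$.

\emph{Rounding.} It remains to put each point of $V$ in a pair of $X\times Y$ within $O(1)$ of $\tilde R$.
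For small and flat points, round the appropriate selected pair of their block. A round point $x\in X$
lies in some $Z_i$; pair it with the point of $Y$ nearest to $T_ix$. By (C3), $T_ix$ is within $O(1)$ of
$Y$ or of $\Omega_i$. In the latter case $\rho_i=O(1)$, and $T_iZ_i$ meets $Y$, so it is again within
$O(1)$ of $Y$. Round points of $Y$ are treated symmetrically.
\end{proof}

\section{Rotations and the algorithm in space}
\label{sec:space}

We first thin out (C4). The numbers $\lambda_{ij}$ are the lambda lengths of \citet{Penner1987}, and we
use their Ptolemy relation.

\begin{lemma}[Outerplanar spanner]
\label{lem:spanner}
One can compute an outerplanar graph on the sites, with edge lengths $\lambda$, in which any two sites
$i,j$ are joined by a path of length at most $2\lambda_{ij}$.
\end{lemma}

\begin{proof}
Order the sites by $t_i$, and call $w_i$ the weight of $i$. Join each site $i$ that is not of maximum
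weight to a \emph{parent}: a strictly heavier site $p$ minimizing $\lambda_{ip}$. If $i,j$ are consecutive
among the sites of one weight, join them by a \emph{level edge}, unless some heavier $k$ has
$\lambda_{ik}+\lambda_{kj}\le\lambda_{ij}$.

\emph{Stretch.} Use downward induction on $\min\{w_i,w_j\}$. If $w_i<w_j$ and $p$ is the parent of $i$, then
\[
\lambda_{pj}\le\lambda_{ip}\frac{w_i}{w_j}+\lambda_{ij}\frac{w_i}{w_p}\le\tfrac12\lambda_{ij}.
\]
So there is a path of length at most $\lambda_{ip}+2\lambda_{pj}\le2\lambda_{ij}$. Consecutive sites of
equal weight are adjacent, or are joined through $k$ by the case just proved. Along sites of equal weight
$\lambda$ is additive, which settles the remaining pairs.

\emph{No crossings.} By construction, a site strictly between the ends of an edge is strictly lighter than
the heavier end. Suppose edges $ip$ and $kq$ have interleaved ends, with $w_i\le w_p$ and $w_k\le w_q$. Then
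$w_k<w_p$ and $w_i<w_q$, so they are not both level edges. Say $q$ is the parent of $k$, so that
$\lambda_{kq}\le\lambda_{kp}$. Four interleaved points on a line satisfy
\[
\lambda_{ip}\lambda_{kq}=\lambda_{ik}\lambda_{pq}+\lambda_{iq}\lambda_{kp}.
\]
If $p$ is the parent of $i$, then $\lambda_{ip}\le\lambda_{iq}$, contradicting this identity. If $ip$ is a
level edge, then also $\lambda_{kq}\le\lambda_{ik}$. The identity then gives
$\lambda_{ip}\ge\lambda_{pq}+\lambda_{iq}$, so the edge $ip$ would have been omitted. Thus the edges can be
drawn as noncrossing arcs above the line.
\end{proof}

\paragraph{Cosets.}
An \emph{alternating product} is an expression $f_1f_2^{-1}f_3\cdots f_{2l}^{-1}f_{2l+1}$, taken
coordinatewise for tuples. The \emph{coset generated} by a nonempty subset of a group is the set of its
alternating products. If that coset has bounded size, products of bounded length suffice. We use the
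following theorem of \citet{FV1998}, which builds on \citet{FHL1980}. For a fixed finite group, a system
of constraints, each confining one variable or a pair of variables to a coset of a subgroup of the group
or its square, can be solved in polynomial time.

Conditions (C1)--(C3) are \emph{stable} in the following sense. If several assignments to the variables of
one condition satisfy it with tolerance $\kappa$, then an alternating product of $l$ of them satisfies it
with tolerance $l\kappa$. Here (C1) is read for one block or one pair of blocks at a time, and (C2) for one
site and one block. Stability follows from the triangle inequality, because
$T_{i,f}T_{i,g}^{-1}T_{i,g'}=T_{i,fg^{-1}g'}$ and these isometries preserve $\Omega_i$. Condition (C4) is
stable too, since the operator norm is orthogonally invariant.

\begin{theorem}[A constant factor in space]
\label{thm:space}
A solution of \textup{(C1)--(C4)} with tolerance $O(1)$ can be found in polynomial time. Hence $\dGH$ has a
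polynomial-time constant-factor approximation in $\R^3$.
\end{theorem}

\begin{proof}
\emph{Step 1: sections.} Delete from the spanner the edges with $\kappa_0\lambda_{ij}\ge1$, and call the
result $G$. On a deleted edge, (C4) always holds with tolerance $2\kappa_0$. By Lemma~\ref{lem:spanner}, it
therefore suffices to enforce (C4) on $G$.

Call a map in the list of site $i$ \emph{admissible} if, with tolerance $\kappa_0$, it satisfies (C3) and,
for each block, satisfies (C2) with some permutation. A \emph{section} on a component of $G$ assigns
admissible maps to its sites so that (C4) holds on its edges with tolerance $\kappa_0$. A rotation and a
reflection are at distance $2$, so a section has constant determinant.

Outerplanar graphs have treewidth at most two. Dynamic programming therefore finds a section with
prescribed values at one or two sites, if one exists, in polynomial time. For each component, store one
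section for every feasible prescription.

\emph{Step 2: finite labels.} Write $\rot(\theta)$ for the rotation by $2\pi\theta$. For a block $\beta$
with first tuple $(a_j)$, put $D_{i\beta}=\max_j|h(a_j)-c_i|$. Let $\delta_i$ be the largest number in
$(0,1]$ with $\delta_iD_{i\beta}\le m_{i\beta}$ for all $\beta$. Changing $g_i$ by $O(\delta_i)$ changes
the tolerance needed in (C2) by $O(1)$.

Suppose $g,g'$ are admissible at $i$ and $g^{-1}g'=\rot(\theta)$. For each block, $T_{i,g}^{-1}T_{i,g'}$
permutes the $a_j$ up to an error $2\kappa_0m_{i\beta}$. A permutation of at most four elements has order
dividing $12$. So the twelfth power of this isometry moves every $a_j$ by $O(m_{i\beta})$, that is,
$\|\rot(12\theta)-I\|\,D_{i\beta}=O(m_{i\beta})$. Hence $\theta$ is within $O(\delta_i)$ of $\frac1{12}\Z$.

Choose an admissible rotation $g^+$ and an admissible reflection $g^-$, taking an arbitrary one if none is
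admissible. The set $\Lambda_i=\{g^\pm\rot(l/12):l\in\Z\}$ is a left coset of a dihedral group of order
$24$. Every admissible $g$ has a \emph{label} $\bar g\in\Lambda_i$ of the same determinant with
$\|g-\bar g\|=O(\delta_i)$.

\emph{Step 3: a coset system.} Introduce variables $\tau_\beta$ and $\gamma_i\in\Lambda_i$. Confine them to
the cosets generated by the following sets:
\begin{enumerate}[label=(\alph*)]
\item for each block and each pair of blocks, the assignments satisfying (C1) with tolerance $\kappa_0$;
\item for each site and block, the pairs $(\bar g,\tau)$ such that $g$ is admissible and $(g,\tau)$ satisfies
(C2) with tolerance $\kappa_0$;
\item for sites $i,j$ of one component, possibly equal, the pairs $(\bar g_i,\bar g_j)$ given by stored
sections.
\end{enumerate}
The solution in Lemma~\ref{lem:system}, with its maps replaced by their labels, solves this system. After
left translation, every domain is a group that embeds in $S_{12}$. So the Feder--Vardi algorithm finds a
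solution $(\tau,\gamma)$. By stability, it satisfies (C1) and (C2) with tolerance $O(1)$.

\emph{Step 4: gluing.} It remains to find maps $g_i=\gamma_i+O(\delta_i)$ that satisfy (C3) and (C4). Work in
one component. By (c), for all $i,j$ there is an alternating product $g^{ij}$ of $O(1)$ stored sections
such that, for $k\in\{i,j\}$,
\[
\det g^{ij}_k=\det\gamma_k,\qquad \|g^{ij}_k-\gamma_k\|=O(\delta_k).
\]
So all the $\gamma_k$ have the same determinant. An alternating product has an odd number of factors, so
some stored section $g^0$ has that determinant too. Write
\[
g^{ij}_k=g^0_k\rot(\theta^{ij}_k),\qquad \gamma_k=\overline{g^0_k}\,\rot(\psi_k),
\]
with $\theta_k^{ij}\in\R/\Z$ and $\psi_k\in\{0,\frac1{12},\dots,\frac{11}{12}\}$. Then $\theta_k^{ij}$ is
within $O(\delta_k)$ of $\psi_k$ for $k\in\{i,j\}$. Also $\theta^{ij}$ changes by $O(\lambda_{kl})$ along
each edge $kl$.

Define $\phi:\R/\Z\to\R$ by $\phi(s)=\min\{s,11(1-s)\}$ for $s\in[0,1]$. This function is $11$-Lipschitz
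and fixes each $\psi_k$. Modulo $1$, $\phi(s)$ is always $s$ or $-11s$. As in the lattice form of the
Stone--Weierstrass theorem, put
\[
F_k=\max_i\min_j\phi(\theta_k^{ij}),\qquad g_k=g_k^0\rot(F_k).
\]
Taking $i=k$ gives $F_k\ge\psi_k-O(\delta_k)$, and taking $j=k$ gives $F_k\le\psi_k+O(\delta_k)$. So
$g_k=\gamma_k+O(\delta_k)$, and (C2) is preserved. Maxima and minima preserve Lipschitz bounds, so
$|F_k-F_l|=O(\lambda_{kl})$ on edges, which gives (C4). Finally, for some $i,j$ depending on $k$, the map
$g_k$ equals $g_k^{ij}$ or $g_k^0\bigl((g_k^{ij})^{-1}g_k^0\bigr)^{11}$. Either is an alternating product of
$O(1)$ admissible maps, so (C3) holds by stability.

Lemma~\ref{lem:system} now turns $(\tau,g)$ into a correspondence of distortion $O(1)$.
\end{proof}

With Theorem~\ref{thm:hard23} this proves Theorem~\ref{thm:main}(b), the last remaining part.

\section{Open questions}
\label{sec:open}

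\paragraph{Ratio and running time.}
We have not optimized $K$, and the best ratio in $\R^3$ is undetermined. The planar scheme has an exponent
polynomial in $1/\varepsilon$, so it is far slower than the algorithm of \citet{Majhi2026}. We do not know
whether the exponent can be made independent of $\varepsilon$.

\paragraph{The bijective distance.}
Theorem~\ref{thm:hard4} rules out a constant ratio for $\dGHbij$ when $d\ge4$, unless
$\mathrm P=\mathrm{NP}$. Both of our algorithms may use a point many times, so they do not settle
dimensions two and three.

\end{document}
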